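\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\bb}{\mathfrak b}
\newcommand{\z}{\mathfrak z}
\newcommand{\lf}{\mathfrak l}
\newcommand{\uu}{\mathfrak u}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\newcommand{\C}{\mathbb C}
\newcommand{\bfI}{\mathbf I}
\newcommand{\bfJ}{\mathbf J}
\newcommand{\sfA}{\mathsf A}
\newcommand{\Q}{\mathsf Q}
\newcommand{\A}{\mathcal A}
\newcommand{\cS}{\mathscr S}
\newcommand{\Ug}{U\g}
\newcommand{\Uhg}{U_\hbar\g}
\newcommand{\ad}{\operatorname{ad}}
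\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Img}{\operatorname{Im}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\title{Uniqueness of quantum groups of indefinite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\g$ be an indecomposable Kac--Moody algebra of indefinite type with invertible Cartan matrix. We classify the formal deformations of $\Ug$ as an associative algebra, with no coproduct, grading or triangular decomposition assumed. If $\g$ is symmetrisable, each of them is the quantum group $\Uhg$, for a unique value of $\hbar^2$ and through an isomorphism which is unique up to conjugation. If it is not, they are all trivial. We also prove that $\Uhg$ is a non--trivial deformation for every infinite--dimensional symmetrisable Kac--Moody algebra, and settle a question of Drinfeld: his completion of $\Uhg$ is a trivial deformation if and only if every proper subdiagram of the Dynkin diagram is of finite type.
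\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Let $\g$ be a symmetrisable Kac--Moody algebra and $\Uhg$ its quantum group. When $\g$ is finite--dimensional, Whitehead's lemma shows that the algebra $\Ug$ is rigid, so that $\Uhg\cong\Ug[[\hbar]]$ \cite{Dr90}. The product of $\Uhg$ then retains no trace of the quantisation. This isomorphism is the starting point for comparing quantum groups with the monodromy of flat connections.

In infinite dimensions, its role is played by the Etingof--Kazhdan equivalence of categories $\mathcal O$ \cite{EK}. Appel and Toledano Laredo deduced from it an isomorphism $\mathcal D_\hbar\cong\mathcal D$ between completions of $\Uhg$ and $\Ug[[\hbar]]$, under which their quantum Weyl group action of the pure braid group is conjugate to the monodromy of the Casimir connection \cite[Sect.~8]{ATL}. They also pointed out that the corresponding question for a smaller completion, asked by Drinfeld \cite[Question 8.2]{Dr92}, was still open.

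Behind these results lies a more basic problem: to find all deformations of the algebra $\Ug$. The aim of this paper is to solve it in indefinite type, and to determine which completions make the quantum group trivial.

\subsection{}\label{ss:intro-main}
The defining relations of $\Uhg$ depend only on $\hbar^2$. Substituting a series $s\in t\C[[t]]$ for $\hbar^2$ therefore gives a deformation $U_s\g$ of $\Ug$ over $\C[[t]]$. Our main result is that there are no others.

\begin{theorem}
Let $\g$ be the Kac--Moody algebra of an indecomposable, invertible generalised Cartan matrix $\sfA$ of indefinite type, and $\A$ a deformation of the associative algebra $\Ug$ over $\C[[t]]$.
\begin{enumerate}
\item If $\sfA$ is symmetrisable, $\A$ is equivalent to $U_s\g$ for a unique $s\in t\C[[t]]$. The equivalence is unique up to an inner automorphism.
\item If $\sfA$ is not symmetrisable, $\A$ is trivial.
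\end{enumerate}
\end{theorem}

Here $\g$ is defined by the Chevalley--Serre relations. The theorem covers all hyperbolic algebras, as well as $E_n$ for $n\geq 10$. A version for singular matrices, in which $s$ is central rather than scalar, is given in \ref{ss:main}.

\subsection{}
The situation is thus opposite to the finite--dimensional one. In indefinite type, the product of $\Uhg$ determines the whole quantum structure. Any deformation of $\Ug$ acquires, once a square root $\hbar$ of $s$ is chosen, a coproduct, an action of the braid group, and the homomorphism from the pure braid group constructed in \cite{ATL}. All three are canonical up to conjugation (see \ref{ss:qW}). Part (2) shows that the symmetrisability assumption in the theory of quantum groups cannot be removed, even if one gives up the coproduct.

\subsection{}\label{ss:intro-drinfeld}
Let $\bfI$ be the set of nodes of the Dynkin diagram. To a simplicial complex $\cS$ on $\bfI$ we attach completions $U^\cS$ and $U^\cS_\hbar$ of $\Ug$ and $\Uhg$. The complex $\{\emptyset\}$ gives the algebra $\mathcal D_\hbar$ of \cite{ATL}, the complex of proper subsets gives Drinfeld's completion, and the complex of all subsets gives $\Uhg$ itself.

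\begin{theorem}
Let $\g$ be any symmetrisable Kac--Moody algebra. The deformation $U_\hbar^\cS$ of $U^\cS$ is trivial if and only if every member of $\cS$ is of finite type. This is also the condition for the Casimir connection to converge in $U^\cS$.
\end{theorem}

For indecomposable $\g$, the answer to Drinfeld's question is therefore positive in finite, affine and strictly hyperbolic type, and negative in all other cases, for example for $E_{10}$. A positive answer for all $\g$ was stated in a remark of \cite[Sect.~4.2]{EK}, and a gap in the argument was found in \cite[Sect.~8.1]{ATL}. Our proof of the ``if'' part is that same argument, applied where it is valid. The converse is new.

\subsection{}
The classical uniqueness statements for $\Uhg$ concern it as a Hopf algebra \cite{Dr87,EK}. Deformations of the Chevalley--Serre presentation without a coproduct were introduced by Bouayad \cite{Bo1,Bo2}, who classified them for $\sltwo$. Multiparameter quantum groups are studied in \cite{GG}, and candidates for non--symmetrisable ones in \cite{Fa}. All of these algebras come with a presentation of a prescribed shape. The main point of Theorem \ref{ss:intro-main} is that an arbitrary deformation admits such a presentation.

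\subsection{}
The proof rests on the fact that, in indefinite type, no non--zero sum of simple roots is dominant. Together with a rank one argument, modelled on Demazure's proof of Bott's theorem \cite{De}, this forces $H^0(\n_+,S\n_+)$ and $H^1(\n_+,S\n_+)$ to vanish in almost all weights. For the coefficient module $\n_+$, the group $H^1$ was computed by Fialowski \cite{Fi} in affine type and by Morita and Zhao \cite{MZ} in general.

We then filter $S\g$ in such a way that $\n_+$ and $\n_-$ commute on the associated graded, as in Popov's contraction \cite{Po}. A K\"unneth argument reduces any first order deformation to one given by finitely many polynomials on $\h^*$. These satisfy a system of differential equations, which we solve. Iterating, we find generators of $\A$ such that
\[
[E_i,F_j]=\delta_{ij}\,e^{\lambda_i}\,\frac{q_i^{h_i}-q_i^{-h_i}}{q_i-q_i^{-1}}
\]
where the $\lambda_i$ are linear in $\h$. Flatness finally ties the $q_i$ together and kills the $\lambda_i$. This last step is in general invisible to first order.

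\subsection{}
We do not classify the deformations of affine algebras. The vanishing of $H^1$ fails for them, because of the derivations $z^{m+1}d/dz$ of the loop algebra. The vanishing of $H^0$ persists, however, and suffices for Theorem \ref{ss:intro-drinfeld}.

\subsection{Outline of the paper}
Section \ref{s:km} fixes notation. Section \ref{s:coh} contains the vanishing results, which are applied to first order deformations in Section \ref{s:first}. The classification is proved in Section \ref{s:main}, and Drinfeld's question is treated in Section \ref{s:drinfeld}.

\section{Kac--Moody algebras and their deformations}\label{s:km}

\subsection{Kac--Moody algebras \cite{Ka,Ku}}\label{ss:km}
Let $\sfA=(a_{ij})_{i,j\in\bfI}$ be a generalised Cartan matrix. Fix a realisation, that is a finite--dimensional complex vector space $\h$ with linearly independent families $h_i\in\h$ and $\alpha_i\in\h^*$ such that $\alpha_j(h_i)=a_{ij}$. Let $\h'$ be the span of the $h_i$, and $\z=\bigcap_i\Ker\alpha_i$. If the realisation is minimal, then $\z\subseteq\h'$, and both $\z$ and $\h/\h'$ have dimension equal to the corank of $\sfA$. We assume minimality only in Sections \ref{s:main} and \ref{s:drinfeld}.

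Let $\Q$ be the root lattice and $\Q_+$ its positive cone, and write $\gamma\leq\gamma'$ if $\gamma'-\gamma\in\Q_+$. For $i\neq j$, set
\[
n_{ij}=1-a_{ij}\qquad\qquad\gamma_{ij}=\alpha_j+n_{ij}\alpha_i
\]
The Lie algebra $\g$ is generated by $\h$ and $\{e_i,f_i\}_{i\in\bfI}$, subject to
\begin{equation}\label{eq:cartan}
[h,h']=0\qquad[h,e_i]=\alpha_i(h)e_i\qquad[h,f_i]=-\alpha_i(h)f_i
\end{equation}
to $[e_i,f_j]=\delta_{ij}h_i$, and to the Serre relations $\ad(e_i)^{n_{ij}}e_j=0=\ad(f_i)^{n_{ij}}f_j$. One has $\g=\n_-\oplus\h\oplus\n_+$, where $\n_\pm$ are presented by the Serre relations, and the adjoint module is integrable \cite[Ch.~1]{Ku}. We set $\bb_\pm=\h\oplus\n_\pm$. If $\sfA$ is symmetrisable, no non--zero ideal of $\g$ lies in $\n_+$ \cite[Thm.~9.11]{Ka}.

Call $\gamma$ dominant if $\gamma(h_i)\geq0$ for all $i$. By \cite[Thm.~4.3]{Ka}, the following holds for indecomposable $\sfA$.
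\begin{itemize}
\item In indefinite type, the only dominant element of $\Q_+$ is $0$.
\item In affine type, a dominant element of $\Q_+$ vanishes on $\h'$.
\end{itemize}
We say that $\sfA$ is \emph{of infinite type} if it is indecomposable, and affine or indefinite.

Recall that on an integrable $\sltwo$--module $V$, the operator $e$ is injective in negative weights, $f$ is injective in positive weights, and $V=\Ker f\oplus\Img e$. In particular, an $\n_+$--invariant weight vector of an integrable $\g$--module has dominant weight.

\subsection{The adjoint module}\label{ss:adjoint}
Let $S=S\g$, and denote the adjoint action by a dot. Symmetrisation is an isomorphism of integrable $\g$--modules $S\to\Ug$. It is the identity on $S\h=U\h$ and maps $S\bb_+$ onto $U\bb_+$. We use it to identify the two modules. In Sections \ref{s:coh} and \ref{s:first}, products are taken in $S$.

Set $Z=S\z$, and choose $y_i\in\h$ with $\alpha_j(y_i)=\delta_{ij}$. Then $S\h=Z[y_i]_{i\in\bfI}$. The derivation $\partial_i=\partial/\partial y_i$ satisfies $\partial_ih=\alpha_i(h)$ for $h\in\h$, so that
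\[
e_i\cdot\phi=-(\partial_i\phi)\,e_i\qquad\qquad f_i\cdot\phi=(\partial_i\phi)\,f_i\qquad\qquad(\phi\in S\h)
\]
When a pair $i\neq j$ is fixed, we write $n=n_{ij}$ and $x_m=\ad(e_i)^me_j$. Thus $x_n=0$, the vectors $x_0,\dots,x_{n-1}$ are a basis of an irreducible module over $\langle e_i,h_i,f_i\rangle$, and $f_i\cdot x_m=m(n-m)x_{m-1}$.

\subsection{Deformations}
A \emph{deformation} of a $\C$--algebra $B$ is a topologically free, unital, associative $\C[[t]]$--algebra $\A$ with an isomorphism $\A/t\A\cong B$. An \emph{equivalence} is a $\C[[t]]$--algebra isomorphism which is the identity modulo $t$. A deformation is \emph{trivial} if it is equivalent to $B[[t]]$.

\subsection{The quantum group}\label{ss:qg}
Given elements $\kappa_i\in tZ[[t]]$, set $\xi_i^2=\kappa_i$ and
\begin{equation}\label{eq:qnumber}
[x]_i=\frac{\sinh(\xi_ix)}{\sinh\xi_i}=x+\frac{\kappa_i}{6}(x^3-x)+O(\kappa_i^2)
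\end{equation}
This is a power series in $\kappa_i$, and so are the corresponding Gaussian binomials $\qbin{n}{k}_i$.

Assume that $\sfA$ is symmetrisable, and fix positive integers $d_i$ with $d_ia_{ij}=d_ja_{ji}$. For $s\in tZ[[t]]$, take $\kappa_i=d_i^2s/4$. Let $U_s\g$ be the $t$--adically complete algebra generated by $\h$ and $\{E_i,F_i\}$, with the relations \eqref{eq:cartan} and
\[
[E_i,F_j]=\delta_{ij}[h_i]_i\qquad\qquad\sum_{k=0}^{n_{ij}}(-1)^k\qbin{n_{ij}}{k}_iX_i^{n_{ij}-k}X_jX_i^k=0\quad(X=E,F,\ i\neq j)
\]
For $t=\hbar$ and $s=\hbar^2$, this is the Drinfeld--Jimbo algebra $\Uhg$ with $q=e^{\hbar/2}$. It is a deformation of $\Ug$, and has a triangular decomposition \cite{Lu}, \cite[Thm.~3.7]{EK}.

It follows that every $U_s\g$ is a deformation of $\Ug$. Indeed, the algebra $U_u\g$ over $\C[[u]]$ is one, since $\C[[\hbar]]$ is free over $\C[[\hbar^2]]$. The algebra $U_s\g$ is the quotient of $U_u\g[[t]]$ by the central element $u-s$, and division by $u-s$ identifies this quotient with $\Ug[[t]]$ as a $\C[[t]]$--module.

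For any $\sfA$, symmetrisable or not, we set $U_0\g=\Ug[[t]]$.

\section{Cohomology of the nilpotent subalgebra}\label{s:coh}

\subsection{The Serre complex}\label{ss:complex}
Let $M$ be a weight module over $\bb_+$. A family $a=(a_l)_{l\in\bfI}$ in $M$ extends uniquely to a $1$--cocycle on the free Lie algebra generated by the $e_l$. Its value on $\ad(e_i)^{n}e_j$ is
\[
D_{ij}\,a=e_i^n\cdot a_j-\sum_{m=0}^{n-1}e_i^{n-1-m}x_m\cdot a_i
\]
Since $\n_+$ is presented by the Serre relations, the weight spaces $H^0(\n_+,M)_\gamma$ and $H^1(\n_+,M)_\gamma$ are computed by the complex
\begin{equation}\label{eq:complex}
M_\gamma\xrightarrow{\ (e_l)\ }\bigoplus_lM_{\gamma+\alpha_l}\xrightarrow{\ (D_{ij})\ }\bigoplus_{i\neq j}M_{\gamma+\gamma_{ij}}
\end{equation}

\subsection{A rank one reduction}\label{ss:demazure}

\begin{lemma}
Let $N$ be an integrable $\g$--module, and assume that $\gamma(h_i)=-k<0$. If $H^1(\n_+,N)_\gamma\neq0$, then $k\geq2$ and $\gamma+(k-1)\alpha_i$ is dominant.
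\end{lemma}

\begin{proof}
Let $a:\n_+\to N$ be a cocycle of weight $\gamma$ whose class is non--zero. Since $N=\Ker f_i\oplus\Img e_i$, we may assume that $f_i\cdot a(e_i)=0$.

Fix $j\neq i$, and let $V$ be the span of the $x_m$. The space $\Hom(V,N)$ is an integrable module over $\langle e_i,h_i,f_i\rangle$, and the map $\iota:N\to\Hom(V,N)$ given by $\iota(v)(x)=x\cdot v$ is equivariant. The cocycle identity reads
\[
e_i\cdot(a|_V)=\iota(a(e_i))
\]
This element lies in $\Img e_i\cap\Ker f_i$, and so vanishes. As $a|_V$ has weight $-k<0$, we get $a|_V=0$.

Thus $a(e_j)=0$ for all $j\neq i$, and therefore $a(e_i)\neq0$. It is a lowest weight vector of weight $2-k$ for $\langle e_i,h_i,f_i\rangle$. Hence $k\geq2$, and $v=e_i^{k-2}\cdot a(e_i)$ is non--zero and killed by $e_i$. It is also killed by each $e_j$, because $\iota(v)=e_i^{k-2}\cdot\iota(a(e_i))=0$. Its weight $\gamma+(k-1)\alpha_i$ is therefore dominant.
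\end{proof}

\subsection{Invariants}\label{ss:H0}

\begin{proposition}
If $\sfA$ is of infinite type, then $H^0(\n_+,S\n_+)_\gamma=0$ for $\gamma\neq0$.
\end{proposition}

\begin{proof}
Let $w\in(S^d\n_+)_\gamma$ be a non--zero invariant. Since $w\in S$, its weight $\gamma\in\Q_+$ is dominant. In indefinite type, this gives $\gamma=0$. In affine type, $\gamma$ vanishes on $\h'$, so that $w$ is killed by the $f_i$ as well. The contractions of $w$ with $d-1$ linear forms on $\g$ then span an ideal of $\g$ contained in $\n_+$. This ideal is non--zero if $d>0$. Hence $d=0$ and $\gamma=0$.
\end{proof}

\subsection{Derivations}\label{ss:H1}

\begin{proposition}
If $\sfA$ is indecomposable of indefinite type and $\gamma\notin-\Q_+$, then $H^1(\n_+,S\n_+)_\gamma=0$.
\end{proposition}

\begin{proof}
By \eqref{eq:complex}, we may assume that $\gamma+\alpha_l\in\Q_+$ for some $l$. We first show that $H^1(\n_+,S)_\gamma=0$. If $\gamma\in\Q_+$, it is not dominant, and we choose $i$ with $\gamma(h_i)<0$. Otherwise, $\gamma+\alpha_l$ is a non--zero sum of simple roots other than $\alpha_l$. We then take $i=l$, and note that $\gamma(h_i)\leq-2$. In both cases, setting $k=-\gamma(h_i)$, the weight $\gamma+(k-1)\alpha_i$ lies in $\Q_+\setminus\{0\}$ and is not dominant. Lemma \ref{ss:demazure} gives the claim.

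By the long exact sequence, it remains to prove that $H^0(\n_+,S/S\n_+)_\gamma=0$. Write $S=S\n_+\otimes S\bb_-$. Filter the second factor by the height of the opposite of the weight, and then by the degree in $\h$. This gives an exhaustive filtration of $S/S\n_+$ by $\bb_+$--submodules, whose subquotients are direct sums of modules $S\n_+\otimes\C_{-\beta}$ with $\beta\in\Q_+$. Since $\gamma+\beta\neq0$, these have no invariants of weight $\gamma$, by Proposition \ref{ss:H0}.
\end{proof}

\section{First order deformations}\label{s:first}

Throughout this section, $\sfA$ is of infinite type.

\subsection{Levels}\label{ss:levels}
Decompose $S$ into the subspaces
\[
S^{\mu,\nu}=(S\n_+)_\mu\otimes S\h\otimes(S\n_-)_{-\nu}\qquad(\mu,\nu\in\Q_+)
\]
We shall consider families $w$, $(a_l)$, $(b_k)$, $(c_{lk})$ and $(\sigma_{ij})$ of elements of $S$, of weights $0$, $\alpha_l$, $-\alpha_k$, $\alpha_l-\alpha_k$ and $\gamma_{ij}$. Their components of \emph{level} $\gamma\in\Q$ are, by definition, those lying in
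\[
S^{\gamma,\gamma}\qquad S^{\gamma+\alpha_l,\gamma}\qquad S^{\gamma,\gamma+\alpha_k}\qquad S^{\gamma+\alpha_l,\gamma+\alpha_k}\qquad S^{\gamma+\gamma_{ij},\gamma}
\]
respectively. The \emph{degree} of a component is its degree in the factor $S\h$.

Let $(X^\bullet,d_X)$ be the complex \eqref{eq:complex} for $M=S\n_+$ in weight $\gamma$. Let $(Y^\bullet,d_Y)$ be its image under the Chevalley involution, with $d_Y=(f_k)$ on $Y^0$. Omitting the factor $S\h$, the five spaces of families of level $\gamma$ are
\[
X^0\otimes Y^0\qquad X^1\otimes Y^0\qquad X^0\otimes Y^1\qquad X^1\otimes Y^1\qquad X^2\otimes Y^0
\]
Levels of families in $X^2\otimes Y^1$ are defined in the same way.

The action of $e_i$ on $S$ is the sum of its actions on the three tensor factors. The first preserves the level and the degree. The second preserves the level and lowers the degree. The third lowers the level by $\alpha_i$. The same holds for $f_k$, with the outer factors exchanged. Hence, up to terms of lower level, or of the same level and lower degree, the operators $(e_l)$ and $(D_{ij})$ act as $d_X$, and $(f_k)$ acts as $d_Y$.

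A \emph{leading term} of a family is a non--zero component whose level is maximal, and whose degree is maximal for that level. Only finitely many levels below a given one can occur. The process of cancelling leading terms which we use below therefore terminates.

\subsection{Cochains of degree zero and one}\label{ss:deg1}
For $u_l,v_k\in S\h$, one has
\begin{equation}\label{eq:gauge}
e_l\cdot(v_kf_k)-f_k\cdot(u_le_l)=-(\partial_ku_l+\partial_lv_k)\,e_lf_k+\delta_{lk}(u_k+v_k)h_k
\end{equation}

\begin{lemma}\hfill
\begin{enumerate}
\item An element of $S_0$ which is killed by all $e_l$ lies in $Z$.
\item Let $a_l\in S_{\alpha_l}$ and $b_k\in S_{-\alpha_k}$ satisfy $e_l\cdot b_k-f_k\cdot a_l=\delta_{lk}p_k$, with $p_k\in Z[h_k]$. Then $p_k\in Zh_k$. If all $p_k$ vanish, there is $w\in S_0$ such that $a_l=e_l\cdot w$ and $b_k=f_k\cdot w$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition \ref{ss:H0}, $d_X$ is injective on $X^0$ and $d_Y$ is injective on $Y^0$ whenever $\gamma\neq0$.

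(1) A leading term is killed by $d_X$, and so has level $0$. The element therefore lies in $S\h$, and is killed by all $\partial_l$.

(2) The levels of $(a,b)$ lie in $\Q_+$, while $p_k$ has level $-\alpha_k$. Let $(\bar a,\bar b)$ be a leading term of level $\gamma\neq0$. Then $d_X\bar b=d_Y\bar a$, and this element lies in
\[
(d_XX^0\otimes Y^1)\cap(X^1\otimes d_YY^0)=d_XX^0\otimes d_YY^0
\]
Hence $\bar a=d_X\bar w$ and $\bar b=d_Y\bar w$ for some $\bar w$. Subtracting $(e_l\cdot\bar w,f_k\cdot\bar w)$ from $(a,b)$ cancels this term, and does not change $e_l\cdot b_k-f_k\cdot a_l$.

We may thus assume that $(a,b)$ has level $0$, that is $a_l=u_le_l$ and $b_k=v_kf_k$. By \eqref{eq:gauge}, $\partial_ku_l+\partial_lv_k=0$ and $p_k=(u_k+v_k)h_k$. The element $u_k+v_k$ lies in $Z[h_k]$ and is killed by $\partial_k$, so it lies in $Z$. If all $p_k$ vanish, then $v_k=-u_k$ and $\partial_ku_l=\partial_lu_k$. Hence $u_l=-\partial_lw$ for some $w\in S\h$, as required.
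\end{proof}

\subsection{Infinitesimal equivalences}\label{ss:linear}

\begin{proposition}
Let $z_i\in Z$. Assume that elements
\[
H(h)=h+\epsilon\psi(h)\qquad E_i=e_i+\epsilon a_i\qquad F_i=f_i+\epsilon b_i
\]
of $\Ug[\epsilon]/(\epsilon^2)$, with $\psi$ linear, satisfy \eqref{eq:cartan} and
\[
[E_i,F_j]=\delta_{ij}\bigl(H(h_i)+\epsilon z_i(h_i^3-h_i)\bigr)
\]
Then all $z_i$ vanish. Moreover, after conjugating by some $1+\epsilon w$, one has $a_i=b_i=0$ and $\psi\in\Hom(\h/\h',Z)$.
\end{proposition}

\begin{proof}
The map $\psi$ is a $1$--cocycle of $\h$. Since $\h$ has no cohomology in non--zero weights, we may assume after conjugation that $\psi$ takes values in weight zero. In the relation
\[
[\psi(h),e_i]+(\ad h-\alpha_i(h))a_i=0
\]
the first term has weight $\alpha_i$, and the second has no component of that weight. Both therefore vanish. Thus $a_i$ has weight $\alpha_i$, similarly $b_i$ has weight $-\alpha_i$, and $\psi(h)\in Z$ by Lemma \ref{ss:deg1} (1). Part (2) of that lemma now applies with $p_i=\psi(h_i)+z_i(h_i^3-h_i)$. It gives $z_i=0=\psi(h_i)$, and then the last claim.
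\end{proof}

\subsection{Non--triviality of the quantum group}\label{ss:nontrivial}

\begin{corollary}
Let $\sfA$ be symmetrisable of infinite type, with any realisation. There is no $\C[[\hbar]]$--algebra homomorphism $\Uhg\to\Ug[[\hbar]]$ which is the identity modulo $\hbar$.
\end{corollary}

\begin{proof}
The relations of $\Uhg$ are the classical ones modulo $\hbar^2$. The first order term of such a homomorphism is therefore a derivation $\delta$ of $\Ug$. After composing with $\exp(-\hbar\delta)$, we may assume that it is zero. The second order terms then satisfy the hypothesis of Proposition \ref{ss:linear} with $z_i=d_i^2/24$, which is impossible.
\end{proof}

\subsection{Cocycles}\label{ss:cocycles}

\begin{definition}
A \emph{cocycle} is a pair of families $c_{lk}\in S_{\alpha_l-\alpha_k}$ and $\sigma_{ij}\in S_{\gamma_{ij}}$ such that, for all $i\neq j$ and all $k$,
\begin{equation}\label{eq:cocycle}
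D_{ij}(c_{\bullet k})+f_k\cdot\sigma_{ij}\ \in\ \delta_{jk}\,S\h\,e_i^{n_{ij}}
\end{equation}
The \emph{coboundary} of $a_l\in S_{\alpha_l}$, $b_k\in S_{-\alpha_k}$ is the pair $c_{lk}=e_l\cdot b_k-f_k\cdot a_l$, $\sigma_{ij}=D_{ij}a$.
\end{definition}

Coboundaries are cocycles. Indeed, $D_{ij}(e_\bullet\cdot b_k)=0$ by the Serre relations. Next, set $e'_l=e_l+a_l\in\g\ltimes S$, and expand $[\ad(e_i')^ne_j',f_k]$ by the Leibniz rule. The terms containing $h_k$ cancel, as in the usual proof that the Serre elements commute with $f_k$. What remains is the identity $f_k\cdot D_{ij}a=D_{ij}(f_k\cdot a)$.

\begin{theorem}
Let $\sfA$ be indecomposable of indefinite type. Up to a coboundary, every cocycle satisfies $c_{lk}=\delta_{lk}p_k$, where
\begin{equation}\label{eq:normal}
p_k=\frac{\dot\kappa_k}{6}(h_k^3-h_k)+h_k\sum_j\dot\lambda_{kj}y_j+z_k
\end{equation}
for some $\dot\kappa_k,\dot\lambda_{kj},z_k\in Z$ with $\dot\lambda_{kj}=\dot\lambda_{jk}$ and $\dot\lambda_{kk}=0$.
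\end{theorem}

The proof occupies \ref{ss:step1}--\ref{ss:step3}.

\subsection{Reduction to polynomials on $\h^*$}\label{ss:step1}
Let $(\bar c,\bar\sigma)$ be a leading term of a cocycle, of level $\gamma\notin-\Q_+$. The right--hand side of \eqref{eq:cocycle} has level $-\alpha_j$, so that
\[
d_X\bar c+d_Y\bar\sigma=0
\]
Choose a complement $Y'$ to $d_YY^0$ in $Y^1$, and write $\bar c=-d_Ya+c'$ with $a\in X^1\otimes Y^0$ and $c'\in X^1\otimes Y'$. Then $d_Y(\bar\sigma-d_Xa)+d_Xc'=0$, and the two summands vanish separately. Since $d_Y$ is injective on $Y^0$, we get $\bar\sigma=d_Xa$. By Proposition \ref{ss:H1}, $c'=d_Xb$ for some $b\in X^0\otimes Y^1$. Subtracting the coboundary of $(a,b)$ therefore cancels $(\bar c,\bar\sigma)$.

As long as some level lies outside $-\Q_+$, so does a maximal one. We may thus assume that all levels lie in $-\Q_+$. This means that
\begin{equation}\label{eq:level0}
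c_{lk}=g_{lk}\,e_lf_k+\delta_{lk}p_k\qquad\qquad\sigma_{ij}=\sum_{r=1}^{n}\sigma_{ij}^{(r)}\,e_i^rx_{n-r}
\end{equation}
with $g_{lk},p_k,\sigma_{ij}^{(r)}\in S\h$. From now on we only use coboundaries of the form \eqref{eq:gauge}, which preserve this shape. Set $\tau_{ij}=\sigma^{(1)}_{ij}/n_{ij}$.

\subsection{The terms containing $f_k$}\label{ss:step2}
Let $u_l\in S\h$, and let $D$ be the $1$--cocycle of the free Lie algebra with $De_l=u_le_l$. It satisfies
\[
Dx_{m+1}=e_i\cdot Dx_m+u_ix_{m+1}+(\partial_j+m\partial_i)u_i\;e_ix_m
\]
By induction, $Dx_m\equiv(u_j+mu_i)x_m+m(\partial_ju_i-\partial_iu_j)e_ix_{m-1}$ modulo $e_i^2$. The coefficient of $e_ix_{n-1}$ in $D_{ij}(u_\bullet e_\bullet)$ is therefore $n(\partial_ju_i-\partial_iu_j)$.

The component of \eqref{eq:cocycle} in $S\bb_+f_k$ is
\begin{equation}\label{eq:fpart}
D_{ij}(g_{\bullet k}e_\bullet)+\sum_r\bigl(\partial_k\sigma_{ij}^{(r)}\bigr)e_i^rx_{n-r}=0
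\end{equation}
In particular, $\partial_k\tau_{ij}=\partial_ig_{jk}-\partial_jg_{ik}$, and so $\tau_{ij}+\tau_{ji}\in Z$.

Consider differential forms in the variables $y_l$ over the ring $Z$. Let $g_k=\sum_lg_{lk}dy_l$, and let $\tau$ be the $2$--form with coefficients $(\tau_{ij}-\tau_{ji})/2$. Then $\partial_k\tau=dg_k$. Adding the coboundary \eqref{eq:gauge} changes $\tau$ by $-du$ and $g_k$ by $-\partial_ku-dv_k$, where $u=\sum_lu_ldy_l$.

Since $\partial_kd\tau=0$ for all $k$, the coefficients of $d\tau$ lie in $Z$. Write them as $3\eta_{ijl}$, with $\eta$ totally antisymmetric. By the Poincar\'e lemma, a choice of $u$ makes the coefficients of $\tau$ equal to $\sum_l\eta_{ijl}y_l$. The coefficients of $dg_k$ are then $\eta_{ijk}$, and a choice of $v_k$ gives
\begin{equation}\label{eq:eta}
g_{jk}=\tfrac12\sum_l\eta_{jkl}\,y_l\qquad\qquad\tau_{ij}\in\sum_l\eta_{ijl}\,y_l+Z
\end{equation}
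Note that $g_{ii}=0$ and $\partial_ig_{ji}=0$.

\subsection{The terms in $S\bb_+$}\label{ss:step3}
Take $k=i$ in \eqref{eq:cocycle}, so that the right--hand side is zero. The component in $S\bb_+$ reads
\begin{multline}\label{eq:free}
g_{ji}\bigl(n\,h_ix_{n-1}-n(n-1)\,e_ix_{n-2}\bigr)+\sum_{m=0}^{n-1}e_i^{n-1-m}\cdot\bigl((\partial_j+m\partial_i)p_i\;x_m\bigr)\\
+\sum_{r=1}^n\sigma_{ij}^{(r)}\bigl(r(n-r)\,e_i^rx_{n-r-1}-r\,h_ie_i^{r-1}x_{n-r}\bigr)=0
\end{multline}
For $j\neq i$, set $\nabla_j=\partial_j-\frac12a_{ij}\partial_i$. These are the partial derivatives with respect to the $y_j$ in the coordinates $h_i,\{y_j\}_{j\neq i}$ of $S\h$ over $Z$. The coefficient of $x_{n-1}$ in \eqref{eq:free} gives
\begin{equation}\label{eq:E0}
\nabla_jp_i=(\tau_{ij}-g_{ji})\,h_i
\end{equation}
By \eqref{eq:eta}, it follows that $\nabla_k\nabla_jp_i=\frac32\eta_{ijk}h_i$ for $j,k\neq i$. The left--hand side is symmetric in $j$ and $k$, so $\eta=0$. Hence $g=0$, and \eqref{eq:fpart} shows that all $\sigma_{ij}^{(r)}$ lie in $Z$.

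Since $\sfA$ is indecomposable of rank at least two, for each $i$ there is a $j$ with $n=n_{ij}\geq2$. The coefficient of $e_ix_{n-2}$ in \eqref{eq:free} gives
\[
(n-1)\sigma_{ij}^{(1)}-2h_i\sigma_{ij}^{(2)}=\partial_i\Bigl(\tbinom n2\partial_j+\tbinom n3\partial_i\Bigr)p_i=\tbinom n2\partial_i\nabla_jp_i-\frac{n(n^2-1)}{12}\partial_i^2p_i
\]
By \eqref{eq:E0}, $\binom n2\partial_i\nabla_jp_i=(n-1)\sigma_{ij}^{(1)}$. Therefore $\partial_i^2p_i\in Zh_i$. Together with \eqref{eq:E0}, this yields
\[
p_i\ \in\ h_i\sum_{j\neq i}\tau_{ij}y_j+Zh_i^3+Zh_i+Z
\]
Finally, given $m_{ij},m_i\in Z$, take $u_i=m_i+\sum_jm_{ij}y_j$ and $v_j=-\sum_im_{ij}y_i$ in \eqref{eq:gauge}. This keeps $g=0$, and adds $h_i\bigl(m_i+\sum_j(m_{ij}-m_{ji})y_j\bigr)$ to $p_i$. A suitable choice brings $p_i$ to the form \eqref{eq:normal}, which proves Theorem \ref{ss:cocycles}.\qed

\section{The classification theorem}\label{s:main}

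In this section, $\sfA$ is indecomposable of indefinite type, and its realisation is minimal.

\subsection{Statement}\label{ss:main}
Let $\A$ be a deformation of $\Ug$. A \emph{frame} of $\A$ consists of a linear lift $h\mapsto\hat h$ of $\h$, and of lifts $E_i,F_i$ of $e_i,f_i$, which satisfy \eqref{eq:cartan}. The elements of a frame generate $\A$ topologically. Hence each $\A/t^m\A$ is the direct sum of its weight spaces, and weight vectors of $\Ug$ lift to weight vectors of $\A$. A frame also defines an embedding $S\h[[t]]\to\A$, under which $Z[[t]]$ is central.

\begin{theorem}
Let $\A$ be a deformation of $\Ug$. If the corank of $\sfA$ is at least $2$, assume that $\A$ has a frame.
\begin{enumerate}
\item If $\sfA$ is symmetrisable, $\A$ is equivalent to $U_s\g$ for a unique $s\in tZ[[t]]$.
\item If $\sfA$ is not symmetrisable, $\A$ is trivial.
\item If $\sfA$ is invertible, the equivalence is unique up to conjugation by an element of $1+t\A$.
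\end{enumerate}
\end{theorem}

When $\sfA$ is invertible, $Z=\C$ and we obtain Theorem \ref{ss:intro-main}. The proof is given in \ref{ss:frame}--\ref{ss:unique}.

\subsection{Existence of frames}\label{ss:frame}

\begin{proposition}
If the corank of $\sfA$ is at most $1$, every deformation of $\Ug$ has a frame.
\end{proposition}

\begin{proof}
Assume that we have lifts satisfying \eqref{eq:cartan} modulo $t^m$, where $m\geq1$. It suffices to correct them by terms in $t^m\A$ so that \eqref{eq:cartan} holds modulo $t^{m+1}$. Define elements of $\Ug$ by the following congruences modulo $t^{m+1}$:
\[
[\hat h,\hat h']\equiv t^m\theta(h,h')\qquad[\hat h,E_i]-\alpha_i(h)E_i\equiv t^ma_i(h)\qquad[\hat h,F_i]+\alpha_i(h)F_i\equiv t^mb_i(h)
\]
By the Jacobi identity, $\theta$ is a $2$--cocycle of $\h$. After correcting $\hat h$, it takes values in weight zero. The Jacobi identity also gives
\[
[\theta(h,h'),e_i]=(\ad h-\alpha_i(h))\,a_i(h')-(\ad h'-\alpha_i(h'))\,a_i(h)
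\]
The left--hand side has weight $\alpha_i$ and the right--hand side has no component of that weight, so both vanish. Thus $\theta$ takes values in $Z$, by Lemma \ref{ss:deg1} (1). Moreover, $a_i$ is a $1$--cocycle for the action of $\h$ shifted by $\alpha_i$. After correcting $E_i$, and likewise $F_i$, we may assume that $a_i(h)$ and $b_i(h)$ have weights $\alpha_i$ and $-\alpha_i$.

Set $\beta=\alpha_i-\alpha_j$. The element $[E_i,F_j]-\delta_{ij}\hat h_i$ is divisible by $t$, and has weight $\beta$ modulo $t^m$. It is therefore of the form $tR+t^mR'$, where $R$ is a polynomial of weight $\beta$ in the lifts. Apply $\ad\hat h-\beta(h)$. The term $tR$ is killed modulo $t^{m+1}$, and $t^mR'$ contributes nothing in weight $\beta$. Hence
\[
[a_i(h),f_j]+[e_i,b_j(h)]=\delta_{ij}\,\theta(h,h_i)
\]
By Lemma \ref{ss:deg1} (2), $\theta(h,h_i)\in Z\cap Zh_i=0$. So $\theta$ factors through $\Lambda^2(\h/\h')$, which is zero. The same lemma gives elements $w(h)$ of weight zero, which we may take linear in $h$, such that $a_i(h)=[e_i,w(h)]$ and $b_i(h)=[f_i,w(h)]$. Adding to $\hat h$ a lift of $t^mw(h)$ completes the step.
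\end{proof}

\subsection{Deformed Serre relations}\label{ss:serre}
A \emph{system of parameters} is a family $\kappa_i,\lambda_{ij}\in tZ[[t]]$ with $\lambda_{ij}=\lambda_{ji}$ and $\lambda_{ii}=0$. Given one, set $\lambda_i=\sum_j\lambda_{ij}y_j$ and
\[
P_i=e^{\lambda_i}[h_i]_i\qquad\qquad\Omega_{ij}=e^{\lambda_j}\sum_{k=0}^n(-1)^k\qbin nk_ie^{2k\lambda_{ij}}[h_j+ka_{ji}]_j
\]
where $n=n_{ij}$. These are elements of $S\h[[t]]$. Given also a frame of $\A$, set
\[
\Sigma_{ij}=\sum_{k=0}^n(-1)^k\qbin nk_ie^{k\lambda_{ij}}E_i^{n-k}E_jE_i^k
\]

\begin{lemma}
Assume that $[E_l,F_k]-\delta_{lk}P_k\in t^m\A$ for all $l,k$, where $m\geq1$. Then $\Sigma_{ij}$ and $\Omega_{ij}$ are divisible by $t^m$. The reductions $c_{lk}$ and $\sigma_{ij}$ of
\[
t^{-m}\bigl([E_l,F_k]-\delta_{lk}P_k\bigr)\qquad\text{and}\qquad t^{-m}\Sigma_{ij}
\]
modulo $t$ form a cocycle.
\end{lemma}

\begin{proof}
We claim that, modulo $t^{m+1}$,
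\begin{equation}\label{eq:SF}
[\Sigma_{ij},F_k]\equiv\delta_{jk}E_i^n\,\Omega_{ij}+t^mD_{ij}(c_{\bullet k})
\end{equation}
This is a variant of the standard computation with the quantum Serre elements. Expand by the Leibniz rule. The terms containing $c$ add up to $t^mD_{ij}(c_{\bullet k})$. In the others, move $P_k$ to the right, using that $h\mapsto h+\beta(h)$ across an element of weight $\beta$. There are no such terms if $k\neq i,j$, and for $k=j$ they give $E_i^n\Omega_{ij}$. For $k=i$, use the identity $\sum_{l=0}^{r-1}[x+2l]_i=[r]_i[x+r-1]_i$. The coefficient of $E_i^{n-r-1}E_jE_i^r$ is then
\[
(-1)^re^{(r+1)\lambda_{ij}}\Bigl(\qbin nr_i[n-r]_i-\qbin n{r+1}_i[r+1]_i\Bigr)e^{\lambda_i}[h_i+r]_i=0
\]
This proves \eqref{eq:SF}.

If $\Sigma_{ij}$ were not divisible by $t^m$, its lowest coefficient would be a non--zero element of $\Ug$ of weight $\gamma_{ij}$ commuting with $f_i$. This is impossible, since $\gamma_{ij}(h_i)=2-a_{ij}>0$. Taking $k=j$ in \eqref{eq:SF}, and using that $\Ug$ is a domain, we see that $\Omega_{ij}$ is divisible by $t^m$ too. The coefficient of $t^m$ in \eqref{eq:SF} is the relation \eqref{eq:cocycle}.
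\end{proof}

\subsection{A normal form to all orders}\label{ss:allorders}

\begin{proposition}
If $\A$ has a frame, there are a frame and a system of parameters such that $[E_l,F_k]=\delta_{lk}P_k$ for all $l,k$. They satisfy $\Sigma_{ij}=0$ and $\Omega_{ij}=0$.
\end{proposition}

\begin{proof}
The relations hold modulo $t$ for any choice. Assume that they hold modulo $t^m$, and let $(c,\sigma)$ be the cocycle of Lemma \ref{ss:serre}. Adding to $E_l$ and $F_k$ weight vectors congruent to $t^ma_l$ and $t^mb_k$ changes $(c,\sigma)$ by the coboundary of $(a,b)$. By Theorem \ref{ss:cocycles}, we may therefore assume that $c_{lk}=\delta_{lk}p_k$, with $p_k$ as in \eqref{eq:normal}.

Choose a linear map $\zeta:\h\to Z$ with $\zeta(h_k)=z_k$, and make the replacements
\[
\kappa_k\mapsto\kappa_k+t^m\dot\kappa_k\qquad\lambda_{kj}\mapsto\lambda_{kj}+t^m\dot\lambda_{kj}\qquad\hat h\mapsto\hat h+t^m\zeta(h)
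\]
Since $\zeta(h)$ is central in $\A$, the result is again a frame. By \eqref{eq:qnumber}, the image of $P_k$ in $\A$ changes by $t^mp_k$ modulo $t^{m+1}$. The relations thus hold modulo $t^{m+1}$. These corrections converge, and the last assertion follows from Lemma \ref{ss:serre}.
\end{proof}

\subsection{Constraints on the parameters}\label{ss:constraints}

\begin{lemma}
If $\Omega_{ij}=0=\Omega_{ji}$, then $\lambda_{ij}=0$ and $a_{ij}^2\kappa_i=a_{ji}^2\kappa_j$.
\end{lemma}

\begin{proof}
Let $\mathbb K$ be an algebraic closure of the fraction field of $Z$, and choose square roots $\xi_i,\xi_j\in t^{1/2}\mathbb K[[t^{1/2}]]$ of $\kappa_i,\kappa_j$. Set $\nu=2\lambda_{ij}$. By Gauss's binomial formula,
\[
\Pi(x):=\sum_{k=0}^n(-1)^k\qbin nk_ix^k=\prod_{l=0}^{n-1}\bigl(1-x\,e^{(n-1-2l)\xi_i}\bigr)
\]
If $\xi_j\neq0$, the equation $\Omega_{ij}=0$ reads
\[
e^{\xi_jh_j}\,\Pi\bigl(e^{\nu+a_{ji}\xi_j}\bigr)=e^{-\xi_jh_j}\,\Pi\bigl(e^{\nu-a_{ji}\xi_j}\bigr)
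\]
Since $h_j$ is transcendental over $Z$, both values of $\Pi$ vanish. If $\xi_j=0$, the coefficient of $h_j$ in $e^{-\lambda_j}\Omega_{ij}$ is $\Pi(e^\nu)$, and the same conclusion holds. Exchanging $i$ and $j$ as well, we get
\[
\nu\pm a_{ji}\xi_j\in\{l\xi_i:l\in\mathbb Z,\ |l|\leq|a_{ij}|\}\qquad\quad\nu\pm a_{ij}\xi_i\in\{l\xi_j:l\in\mathbb Z,\ |l|\leq|a_{ji}|\}
\]
If $a_{ij}=0$, this gives $\nu=0$. Otherwise, $\nu$, $\xi_i$ and $\xi_j$ lie on a common line over $\mathbb Q$. With respect to an absolute value on that line,
\[
|\nu|+|a_{ji}\xi_j|\leq|a_{ij}\xi_i|\qquad\qquad|\nu|+|a_{ij}\xi_i|\leq|a_{ji}\xi_j|
\]
Hence $\nu=0$ and $a_{ij}\xi_i=\pm a_{ji}\xi_j$.
\end{proof}

\begin{remark}
If $a_{ij},a_{ji}\leq-3$, then $\Omega_{ij}$ and $\Omega_{ji}$ have no terms linear in the parameters. This is why we work to all orders, instead of relying on the second Hochschild cohomology of $\Ug$.
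\end{remark}

\subsection{Existence of the equivalence}
By \ref{ss:frame}--\ref{ss:constraints}, $\A$ has a frame such that $[E_i,F_j]=\delta_{ij}[h_i]_i$, where $a_{ij}^2\kappa_i=a_{ji}^2\kappa_j$ for all $i\neq j$. The $E_i$ satisfy the quantum Serre relations $\Sigma_{ij}=0$. So do the $F_i$, by Lemma \ref{ss:serre} applied after the Chevalley involution.

Since $\sfA$ is indecomposable, the $\kappa_i$ are either all zero, or all non--zero. In the second case, their ratios are squares of positive rational numbers. Writing $\kappa_i=d_i^2s/4$ with positive integers $d_i$, we get $d_ia_{ij}=d_ja_{ji}$. Thus $\sfA$ is symmetrisable, and after rescaling $s$ the $d_i$ are those of \ref{ss:qg}. In the first case, set $s=0$.

In both cases, the frame defines a homomorphism $U_s\g\to\A$ which is the identity modulo $t$. It is an isomorphism, since both algebras are topologically free.

\subsection{Uniqueness}\label{ss:unique}
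Let $\phi:U_s\g\to U_{s'}\g$ be an equivalence. Assume that $s\equiv s'$ modulo $t^m$, and that $\phi$ maps each generator to the corresponding one modulo $t^m$. This holds for $m=1$.

Let $z\in Z$ be the coefficient of $t^m$ in $s-s'$. By \eqref{eq:qnumber}, the terms of order $m$ in the images of the generators satisfy the hypothesis of Proposition \ref{ss:linear} with $z_i=d_i^2z/24$. Hence $z=0$. Moreover, after composing $\phi$ with conjugation by an element of $1+t^mU_{s'}\g$, these terms reduce to a map $\psi\in\Hom(\h/\h',Z)$. Since $\z\subseteq\h'$, the assignment $h\mapsto h-t^m\psi(h)$ extends to an automorphism of $U_{s'}\g$ fixing the $E_i$ and $F_i$. Composing with it, we obtain our assumption for $m+1$. Thus $s=s'$.

If $\sfA$ is invertible, then $\psi=0$ at each step. The product of the conjugating elements converges, and so $\phi$ is inner. The same argument applies when $\sfA$ is not symmetrisable and $s=s'=0$. This completes the proof of Theorem \ref{ss:main}.\qed

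\subsection{The quantum Weyl group of a deformation}\label{ss:qW}
Let $\mathcal B_W$ and $\mathcal P_W$ be the braid and pure braid groups of $\g$. The first acts on $\Uhg$ by Lusztig's automorphisms \cite{Lu}. By \cite[Thm.~4.5]{ATL}, the quantum Weyl group operators of $\mathcal P_W$ are given, up to a sign character, by a homomorphism $\mathscr K:\mathcal P_W\to(\Uhg)^\times$.

\begin{corollary}
Let $\sfA$ be symmetrisable and invertible, $\A$ a deformation of $\Ug$ with parameter $s$, and $\hbar\in\C[[t^{1/2}]]$ a square root of $s$. Then $\A[t^{1/2}]$ carries a topological Hopf algebra structure, an action of $\mathcal B_W$, and a homomorphism $\mathcal P_W\to\A[t^{1/2}]^\times$. Up to simultaneous conjugation, these depend only on $\A$ and $\hbar$.
\end{corollary}

\begin{proof}
Transport these structures from $\Uhg$ by Theorem \ref{ss:main} (1), and use (3).
\end{proof}

\section{Drinfeld's question}\label{s:drinfeld}

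In this section, $\sfA$ is any symmetrisable generalised Cartan matrix.

\subsection{Completions}\label{ss:completions}
Let $\cS$ be a non--empty family of subsets of $\bfI$ which is closed under taking subsets. For $n\geq1$, set
\[
B_n=\Bigl\{\sum_i\beta_i\alpha_i\in\Q_+\ :\ \{i:\beta_i\geq n\}\notin\cS\Bigr\}
\]
This set is stable under adding elements of $\Q_+$. The left ideal of $\Ug$ generated by the $(U\n_+)_\beta$ with $\beta\in B_n$ is therefore
\[
I_n=\bigoplus_{\beta\in B_n}U\bb_-\otimes(U\n_+)_\beta
\]
It is stable under right multiplication by $\bb_+$, and $I_{n+1}f_i\subseteq I_n$. Hence each vector of $V_n=\Ug/I_n$ is killed by some $I_{n'}$, and $U^\cS=\varprojlim V_n$ is an algebra acting on each $V_n$.

Define closed left ideals $I_n^\hbar\subseteq\Uhg$ in the same way, and set $U_\hbar^\cS=\varprojlim\Uhg/I_n^\hbar$. By the triangular decomposition, $\Uhg/I_n^\hbar\cong V_n[[\hbar]]$ as $\C[[\hbar]]$--modules, compatibly in $n$. Thus $U_\hbar^\cS$ is a deformation of $U^\cS$. Three cases are familiar.
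\begin{itemize}
\item For $\cS=\{\emptyset\}$, one obtains the algebra $\mathcal D_\hbar$ of \cite[Sects.~3.1 and 8.1]{ATL}.
\item If $\cS$ consists of the proper subsets of $\bfI$, then $B_n=n\sum_i\alpha_i+\Q_+$, and $U^\cS_\hbar$ is Drinfeld's completion \cite[Sect.~8]{Dr92}, denoted $\mathcal Q_\hbar$ in \cite{ATL}.
\item If $\bfI\in\cS$, then $U^\cS_\hbar=\Uhg$.
\end{itemize}

\subsection{The triviality criterion}\label{ss:criterion}
For a positive root $\alpha$, let $\mathcal K_\alpha^+=\sum_re^{(r)}_{-\alpha}e^{(r)}_\alpha$, where $\{e^{(r)}_{\pm\alpha}\}$ are dual bases of $\g_{\pm\alpha}$. These are the residues of the Casimir connection, up to a common scalar.

\begin{theorem}
The following are equivalent.
\begin{enumerate}
\item Every $\bfJ\in\cS$ is of finite type.
\item The Casimir connection converges in $U^\cS$, that is each $I_n$ contains all but finitely many $\mathcal K^+_\alpha$.
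\item The deformation $U_\hbar^\cS$ is trivial.
\end{enumerate}
\end{theorem}

\begin{corollary}
Drinfeld's completion of $\Uhg$ is a trivial deformation if and only if every proper subdiagram of the Dynkin diagram is of finite type. The algebra $\Uhg$ is a trivial deformation if and only if $\g$ is finite--dimensional.
\end{corollary}

For $\bfJ\subseteq\bfI$, let $\varpi_\bfJ=\sum_{i\notin\bfJ}y_i$. Write $\g=\uu_-\oplus\lf\oplus\uu_+$ according to the sign of the eigenvalues of $\ad\varpi_\bfJ$. Then $\lf$ is the Kac--Moody algebra of the submatrix $\sfA_\bfJ$, with realisation $\h$. The theorem is proved in \ref{ss:conv}--\ref{ss:negative}.

\subsection{Convergence of the Casimir connection}\label{ss:conv}
One has $\mathcal K_\alpha^+\in I_n$ if and only if $\alpha\in B_n$. If some $\bfJ\in\cS$ is not of finite type, there are infinitely many roots supported on $\bfJ$, and none of them lies in $B_n$.

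Conversely, assume (1). A positive root $\alpha\notin B_n$ satisfies $\alpha(\varpi_\bfJ)\leq n|\bfI|$ for some $\bfJ\in\cS$. Since $\bfJ$ is of finite type, $\lf$ is finite--dimensional, and so is the integrable $\lf$--module generated by the $e_i$, $i\notin\bfJ$. This module generates $\uu_+$, so all eigenspaces of $\ad\varpi_\bfJ$ are finite--dimensional. There are therefore only finitely many such $\alpha$. Thus (1) and (2) are equivalent.

\subsection{The Etingof--Kazhdan isomorphism}
Call a $\g$--module $V$ \emph{equicontinuous} if each of its vectors is killed by $\g_\alpha$ for all but finitely many $\alpha>0$. We use the following form of \cite[Thms.~4.1--4.2]{EK}, see \cite[Sects.~7.1 and 8.1]{ATL}. For any equicontinuous $V$, there is an action of $\Uhg$ on $V[[\hbar]]$ which is natural in $V$, reduces to the given action modulo $\hbar$, and restricts to the given action of $\h$.

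Assume (1). By \ref{ss:conv}, the modules $V_n$ are equicontinuous, and we can follow the argument of \cite[Sect.~4.2]{EK}. Let $1_n\in V_n$ be the cyclic vector. For $x\in\Uhg$, the vectors $x\,1_n$ are compatible by naturality, and define an element $\phi(x)\in U^\cS[[\hbar]]$. Any $v\in V_n$ is the image of $1_{n'}$ under a morphism $V_{n'}\to V_n$, so that $x\,v=\phi(x)v$. Hence $\phi$ is an algebra homomorphism, and it is the identity on $\h$.

If $x$ has weight $\beta\in B_n$, then $x\,1_n$ has weight $\beta$ for the adjoint action of $\h$ on $V_n[[\hbar]]$. No weight of $V_n$ lies in $B_n$, so $x\,1_n=0$. Thus $\phi$ induces maps $\Uhg/I_n^\hbar\to V_n[[\hbar]]$. These are the identity modulo $\hbar$, and are therefore bijective. Their limit is an equivalence $U^\cS_\hbar\cong U^\cS[[\hbar]]$, which proves (3).

\subsection{The obstruction}\label{ss:negative}
Assume that (3) holds and that (1) fails. There is then a connected $\bfJ\in\cS$ of infinite type, and a homomorphism $\phi:\Uhg\to U^\cS[[\hbar]]$ which is the canonical map modulo $\hbar$. We make no continuity assumption on $\phi$ with respect to the ideals $I_n$. Set $\varpi=\varpi_\bfJ$.

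The operator $\ad\varpi$ is diagonalisable on each $V_n$. Hence $U^\cS=C\oplus C'$, where $C$ is its kernel and $C'$ its image, and $\ad\varpi$ is invertible on $C'$. Note that $C$ is a subalgebra and that $[C,C']\subseteq C'$. Conjugating $\phi$ successively by elements of $1+\hbar^mC'$, we may assume that $\phi(\varpi)\in C[[\hbar]]$. Then $\ad\phi(\varpi)$ preserves $C[[\hbar]]$ and $C'[[\hbar]]$, and is invertible on the latter. Since $U_\hbar\lf$ commutes with $\varpi$, it follows that
\[
\phi(U_\hbar\lf)\subseteq C[[\hbar]]
\]

Because $\bfJ\in\cS$, no element of $B_1$ is supported on $\bfJ$, and so $I_1\subseteq\Ug\,\uu_+$. The algebra $U^\cS$ therefore acts on $\Ug/\Ug\,\uu_+\cong U\uu_-\otimes U\lf$, commuting with the right action of $U\lf$. The subalgebra $C$ preserves the kernel of $v\mapsto\varpi v-v\varpi$, which is $U\lf$. This gives an algebra homomorphism
\[
C\to\operatorname{End}_{U\lf}(U\lf)=U\lf
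\]
which is the identity on $U\lf$. Composing it with $\phi$, we obtain a homomorphism $U_\hbar\lf\to U\lf[[\hbar]]$ which is the identity modulo $\hbar$. This contradicts Corollary \ref{ss:nontrivial}, and completes the proof of Theorem \ref{ss:criterion}.\qed

\end{document}
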